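\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\rrk}{\overline{\rk}}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}

\title[Valuative partitions and sharp incidence bounds]{Valuative partitions and sharp incidence bounds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

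\begin{document}

\begin{abstract}
Let $F$ be a field with a valuation whose residue field is $\Fq$. We show that a $K_{d,s}$-free algebraic relation between $m$ points of $F^k$ and $n$ points of $F^\ell$ has $O(q^{(k-1)\epsilon}m^{1-\epsilon}n^{1-\frac{1-\epsilon}{d}}+m+n)$ edges, where $\epsilon=\frac{d-1}{kd-1}$. This determines the best possible exponent in a theorem of Tartarotti. For points and lines in $F^2$ the bound is $O(q^{1/3}(mn)^{2/3}+m+n)$, which is sharp in $m$, $n$ and $q$. The main tool is a partition theorem for valued fields.
We then remove the valuation from the hypotheses. In every field of positive characteristic with finite algebraic part, $m$ points and $n$ lines have $O((mn)^{2/3+\eta}+m+n)$ incidences, for each $\eta>0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E\subseteq A\times B$ be a relation between finite sets of sizes $m$ and $n$. We call $E$ \emph{$K_{d,s}$-free} if any $d$ elements of $A$ have fewer than $s$ common neighbours in $B$. Without further information on $E$, one has the following estimate.

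\begin{fact}[K\H{o}v\'ari-S\'os-Tur\'an \cite{KST}]\label{fact: KST}
If $E$ is $K_{d,s}$-free, then $|E|=O_{d,s}(mn^{1-1/d}+n)$.
\end{fact}

Geometry can force much more. Write $I(P,L)$ for the number of incidences between a set $P$ of points and a set $L$ of lines.

\begin{fact}[Szemer\'edi-Trotter \cite{ST}]\label{fact: ST}
For $m$ points and $n$ lines in $\mathbb R^2$,
\[I(P,L)=O\big((mn)^{2/3}+m+n\big).\]
\end{fact}

Fox et al.\ \cite{FPSSZ} extended this to semi-algebraic relations, with a small loss in the exponent which Tidor and Yu \cite{TY} removed. In characteristic $p$, Lewko \cite{Lewko} recently proved Fact \ref{fact: ST} with an extra term $mn/p$. Miao and Xie \cite{MX} found this independently over prime fields, and Le Quang-Ham \cite{LQH} extended it to planar algebraic relations. Yu \cite{Yu} determined the tight point-line bound over algebraically closed fields. For fixed $p$, none of these results saves a power over Fact \ref{fact: KST}, since they apply to fields with arbitrarily large finite subfields.

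Bays and Martin \cite{BM} obtained a power saving for all $K_{d,s}$-free algebraic relations in a field which has a valuation with finite residue field $\Fq$. Such fields include $\Fq(t)$, $\Fq((t))$ and all finitely generated fields. Tartarotti \cite{Tar} made the saving independent of $q$, proving a bound
\begin{equation}\label{eq: shape}
O\big(m^{1-\epsilon}n^{1-\frac{1-\epsilon}{d}}+m+n\big)
\end{equation}
with an unspecified $\epsilon>0$ depending on $d$ and on the complexity of the relation. We find the optimal $\epsilon$.

\begin{main}[Special case of Theorem \ref{thm: general}]\label{thm: intro 1}
Let $F$ have a valuation with residue field $\Fq$, let $k,\ell,d\geq2$, and let $E\subseteq F^k\times F^\ell$ be a Boolean combination of at most $c$ hypersurfaces of degree at most $c$. If $A\subseteq F^k$ and $B\subseteq F^\ell$ have sizes $m$ and $n$, and $E(A,B):=E\cap(A\times B)$ is $K_{d,s}$-free, then
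\[|E(A,B)|=O_{k,\ell,c,d,s}\big(q^{(k-1)\epsilon}\,m^{1-\epsilon}n^{1-\frac{1-\epsilon}{d}}+m+n\big),\qquad \epsilon=\frac{d-1}{kd-1}.\]
\end{main}

For all $k,\ell,d\geq 2$ and all $q$, the statement becomes false over $\Fq(t)$ if $\epsilon$ is increased (Example \ref{ex: sharp}). As in \cite{BM,Tar}, the full theorem also allows comparisons of valuations in the definition of $E$.

For points and lines, Tartarotti \cite{Tar} proved the bound $O_q(m^{8/9}n^{5/9}+m+n)$, which has exponent $13/9$ when $m=n$. We obtain the exponent $4/3$, together with the correct dependence on $q$.

\begin{main}\label{thm: intro 2}
Let $F$ have a valuation with residue field $\Fq$. For $m$ points and $n$ lines in $F^2$,
\[I(P,L)=O\big(q^{1/3}(mn)^{2/3}+m+n\big),\]
with an absolute implied constant. Over $\Fq(t)$ there are arbitrarily large configurations with exactly $q^{1/3}(mn)^{2/3}$ incidences.
\end{main}

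The \emph{algebraic part} of a field of characteristic $p$ is its intersection with $\mathbb F_p^{\mathrm{alg}}$. Following Hrushovski \cite{Hr}, Bays and Martin suggest that the incidence bounds of characteristic zero should persist whenever the algebraic part is finite. This condition is necessary, and they show that it is strictly weaker than having a valuation with finite residue field \cite[Section 4]{BM}. For points and lines we confirm the suggestion, up to an arbitrarily small loss in the exponent.

\begin{main}\label{thm: intro 3}
For each $\eta>0$ there is $C_\eta$ with the following property. If $F$ is a field of positive characteristic with algebraic part $\Fq$, then for $m$ points and $n$ lines in $F^2$,
\[I(P,L)\leq\max(C_\eta,q^{1/3})\,(mn)^{2/3+\eta}+m+n.\]
\end{main}

The closest earlier result that we know of is due to Jones \cite{Jones}, who obtained the exponent $\frac32-\frac1{12838}$ for $m=n$ in finite fields, for point sets that avoid subfields in a suitable sense. We have not been able to remove $\eta$ from Theorem \ref{thm: intro 3}, or to extend that theorem to general algebraic relations.

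By the argument of Elekes \cite{Elekes}, Theorem \ref{thm: intro 2} gives $\max(|A+A|,|AA|)\gg q^{-1/4}|A|^{5/4}$ for finite $A\subseteq\Fq((t))$. This improves the exponent $6/5-o(1)$ of Bloom and Jones \cite{BJ}.

The proofs in \cite{BM,Tar} go through distal cell decompositions and the cutting lemma of \cite{CGS}. We use instead a non-archimedean counterpart of the polynomial partitioning of Guth and Katz \cite{GK}, in a multilevel form comparable to those of \cite{Walsh,TY}. We apply a Veronese embedding, choose coordinates in which the reduction of the point set is well distributed, and essentially take the fibres of the reduction map as cells. There are few cells because a variety of given degree has few $\Fq$-points.

Theorem \ref{thm: intro 3} needs a different idea, as every residue field may be very large. We show that an extremal configuration is well distributed at each valuation. The product formula then shows that no two points on one of its lines ever have the same reduction, so that their cross-ratios are constants.

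\subsection{Overview}
Section \ref{sec: background} collects notation and known results. We prove the partition theorem in Section \ref{sec: partitions}, and deduce Theorems \ref{thm: intro 1} and \ref{thm: intro 2} in Section \ref{sec: finite residue}. Theorem \ref{thm: intro 3} is proved in Section \ref{sec: algebraic part}, which uses only Lemma \ref{lem: balance} from the intervening sections.

\section{Background}\label{sec: background}

\subsection{Notation and valued fields}
Let $(F,v)$ be a valued field, with arbitrary value group. For $w\in F^N$, put $v(w):=\min_iv(w_i)$, and call $w$ \emph{primitive} if $v(w)=0$. The \emph{reduction} of a nonzero vector is the projective point over the residue field represented by a primitive multiple of it. Lines in the projective plane are reduced by reducing their equations.

Fix an algebraically closed, non-trivially valued extension $K$ of $F$. Write $\OO$, $\mm$ and $\Bbbk$ for its valuation ring, maximal ideal and residue field. The field $\Bbbk$ is algebraically closed. Varieties are taken over $K$.

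A subset of $F^k$ is \emph{valuative of complexity at most $c$} if it is a Boolean combination of at most $c$ sets
\[U_{f,g}:=\{a\in F^k:v(f(a))<v(g(a))\},\]
where $f,g$ are polynomials of degree at most $c$. The zero set of $f$ is the complement of $U_{f,0}$. A set $U$ \emph{crosses} a set $\Delta$ if it contains some but not all elements of $\Delta$.

\begin{remark}\label{rem: no zeros}
When studying $U_{f,g}$ on a finite set $A$, we may assume that $f,g$ have coefficients in $K$ and no zeros on $A$. Indeed, add to both a nonzero constant whose valuation exceeds all the finite values $v(f(a))$, $v(g(a))$ with $a\in A$. This does not change $U_{f,g}\cap A$.
\end{remark}

\subsection{Counting types}
The order of magnitude in the next lemma is due to Basu and Patel \cite{BP}. We need a constant independent of the field, and obtain one by adapting the argument of R\'onyai, Babai and Ganapathy \cite{RBG}.

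\begin{lemma}\label{lem: patterns}
If $f_1,g_1,\dots,f_n,g_n$ have degree at most $c$, there are at most $\binom{cn+k}{k}$ sets of the form $\{i:a\in U_{f_i,g_i}\}$ with $a\in F^k$.
\end{lemma}
\begin{proof}
Choose a witness $a_S$ for each such set $S$, and apply Remark \ref{rem: no zeros} to the witnesses. Put $h_S:=\prod_{i\in S}f_i\prod_{i\notin S}g_i$. Then $v(h_T(a_S))\geq v(h_S(a_S))$, with strict inequality unless $T\supseteq S$. Hence the matrix $\big(h_T(a_S)/h_S(a_S)\big)_{S,T}$ is unitriangular modulo $\mm$ in a suitable order. So the $h_S$ are linearly independent polynomials of degree at most $cn$.
\end{proof}

\begin{fact}[{\cite[Theorem 2.1]{FPSSZ}}]\label{fact: VC}
Let $E\subseteq A\times B$ be $K_{s,s}$-free. Suppose that on each nonempty $A'\subseteq A$, the neighbourhoods of the elements of $B$ have at most $C|A'|^\ell$ distinct traces. Then $|E|=O_{C,\ell,s}(|A||B|^{1-1/\ell}+|B|)$.
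\end{fact}

Combining these two statements, and then exchanging the two sides, gives the following.

\begin{corollary}\label{cor: VC}
If $E\subseteq F^k\times F^\ell$ is valuative of complexity at most $c$ and $E(A,B)$ is $K_{d,s}$-free, then $|E(A,B)|$ is both $O(|A||B|^{1-1/\ell}+|B|)$ and $O(|B||A|^{1-1/k}+|A|)$. The constants depend only on $k,\ell,c,d,s$.
\end{corollary}

\subsection{Commutative algebra}
We use three standard results. The first two need no Noetherian hypothesis.

\begin{fact}[{\cite[Theorem 67]{Kap}}]\label{fact: u}
Let $R$ be an integrally closed local domain and $h\neq0$ an element of its fraction field. If $h$ is a root of a polynomial over $R$ with some unit coefficient, then $h\in R$ or $h^{-1}\in R$.
\end{fact}

\begin{fact}[{Zariski's Main Theorem \cite[Tag 00Q9]{Stacks}}]\label{fact: ZMT}
Let $S$ be a finitely generated $T$-algebra and $T'$ the integral closure of $T$ in $S$. If a prime $\mathfrak p$ of $S$ is isolated in its fibre over $\Spec T$, then $T'_\theta=S_\theta$ for some $\theta\in T'\setminus\mathfrak p$. In particular, no other prime of $S$ has the same intersection with $T'$.
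\end{fact}

\begin{fact}[{Wiebe; see \cite[Section 2.3]{BH}}]\label{fact: Wiebe}
Let $z\in K^j$ be an isolated common zero of $f_1,\dots,f_j\in K[x_1,\dots,x_j]$, and write $f_i=\sum_lg_{il}(x_l-z_l)$. Then $\det(g_{il})$ is nonzero in the local ring of $K[x]/(f_1,\dots,f_j)$ at $z$.
\end{fact}

\section{Valuative partitions}\label{sec: partitions}

The aim of this section is the following theorem.

\begin{theorem}\label{thm: partition}
Let $(F,v)$ have residue field $\Fq$, let $A\subseteq F^k$ have size $m$, and let $r\geq1$ be real. Then $A$ can be partitioned into $O_k((qr)^k)$ cells so that, for every valuative set $U$ of complexity at most $c$,
\begin{enumerate}
\item[(i)] $U$ crosses $O_{k,c}((qr)^{k-1})$ cells;
\item[(ii)] the cells crossed by $U$ contain $O_{k,c}(m/r)$ points in total.
\end{enumerate}
\end{theorem}

The bound in (ii) does not involve $q$. This is what produces the sharp power of $q$ in Theorem \ref{thm: intro 2}.

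\subsection{Balanced coordinates}
Let $(w_a)_{a\in A}$ be a finite family of nonzero vectors in $F^N$. For $Z\subseteq A$, let $\rk Z$ be the rank of $(w_a)_{a\in Z}$ and $\rrk Z$ the rank of their reductions. The next lemma holds in every valued field. Its proof is a combinatorial version of Langton's method of semistable reduction \cite{Langton}.

\begin{lemma}\label{lem: balance}
Let $u>0$, and suppose that $|Z|\leq u\rk Z$ for all $Z\subseteq A$. Then, after a linear change of coordinates over $F$, we have $|Z|\leq u\,\rrk Z$ for all $Z\subseteq A$.
\end{lemma}
\begin{proof}
Given coordinates, put $\varphi(S):=|S|-u\,\rrk S$, and let $Z$ have the largest size among the sets maximizing $\varphi$. The pair $(\varphi(Z),|Z|)$ has finitely many possible values. Choose coordinates minimizing it lexicographically, and suppose for a contradiction that $\varphi(Z)>0$. Then $j:=\rrk Z<\rk Z$.

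Scale each $w_a$ to be primitive. After an invertible change of coordinates over the valuation ring, the first $j$ standard basis vectors occur among the $w_a$ with $a\in Z$. Write $w_a=(w_a',w_a'')\in F^j\times F^{N-j}$. For $a\in Z$ we have $v(w_a'')>0$. For $a\notin Z$ we have $v(w_a'')=0$, since otherwise adding $a$ to $Z$ would increase $\varphi$.

Let $t$ be an entry of least valuation in the vectors $w_a''$ with $a\in Z$. It is nonzero because $\rk Z>j$. Divide the last $N-j$ coordinates by $t$. With bars denoting residues, the new reductions are
\[\big(\overline{w_a'},\overline{w_a''/t}\big)\quad(a\in Z),\qquad \big(0,\overline{w_a''}\big)\quad(a\notin Z).\]
By considering the projection to the first $j$ coordinates and its kernel, we see that the new reduced rank of any $S$ is at least $\rrk(S\cap Z)+\rrk(S\cup Z)-j$. The new function $\varphi'$ therefore satisfies
\[\varphi'(S)\leq\varphi(S\cap Z)+\varphi(S\cup Z)-\varphi(Z)\leq\varphi(Z).\]
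If $\varphi'(S)=\varphi(Z)$, then $S\cup Z$ maximizes $\varphi$, so $S\subseteq Z$. Also $S\neq Z$, since the new reduced rank of $Z$ exceeds $j$. This contradicts the choice of coordinates.
\end{proof}

\subsection{Hilbert functions}
For $Z\subseteq K^k$, let $H_Z(D)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $D$. The next lemma will let us verify the hypothesis of Lemma \ref{lem: balance}. It combines the finite degree closure of Nie and Wang \cite{NW} with an interpolation estimate of Chardin and Philippon \cite{CP}. We include a proof of the latter by the B\'ezoutian method of \cite{SS}.

\begin{lemma}\label{lem: cover}
For each integer $D\geq1$, every $Z\subseteq K^k$ is covered by irreducible varieties $W_i$ with $\sum_i\deg(W_i)D^{\dim W_i}=O_k(H_Z(D))$.
\end{lemma}
\begin{proof}
We begin with interpolation at an isolated point.

\underline{Claim:} Let $V\subseteq K^j$ be defined by polynomials of degree at most $D$, and let $z$ be an isolated point of $V$. Some polynomial of degree at most $jD$ equals $1$ at $z$ and vanishes on $V\setminus\{z\}$.

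\begin{proof}[Proof of Claim]
Take generic linear combinations $f_1,\dots,f_j$ of the defining polynomials, so that $z$ is still an isolated zero. The local ring $Q_z$ of $Q:=K[x]/(f_1,\dots,f_j)$ at $z$ is a finite-dimensional direct factor of $Q$. It consists of the elements killed by a power of the maximal ideal of $z$.

Write $f_i(x)-f_i(y)=\sum_lg_{il}(x,y)(x_l-y_l)$ with $\deg g_{il}<D$, and put $G:=\det(g_{il})$. Applying a functional on $Q_z$ to $G$ in the variable $y$ defines a map $Q_z^*\to Q$. By Cramer's rule, $(x_l-y_l)G$ lies in the ideal generated by the $f_i(x)$ and $f_i(y)$. So the map is $K[x]$-linear, and its image lies in $Q_z$.

The socle of $Q_z^*$ is spanned by evaluation at $z$, whose image $G(x,z)$ is nonzero by Fact \ref{fact: Wiebe}. Thus the map is injective, and its image is all of $Q_z$. In particular, the identity element of $Q_z$ is represented by a polynomial of degree at most $jD$.
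\end{proof}

Let $Y\supseteq Z$ be the common zero set of the polynomials of degree at most $D$ vanishing on $Z$, so that $H_Y(D)=H_Z(D)$. Let $Y_e$ be the union of its $e$-dimensional irreducible components, and let $\pi:K^k\to K^e$ be a generic linear map. For $t$ in a dense open set, $Y\cap\pi^{-1}(t)$ has at least $\deg Y_e$ isolated points. Choose $\binom{D+e}{e}$ such values $t$ that impose independent conditions on polynomials of degree at most $D$. Multiplying interpolating polynomials in $t$ by those of the claim gives
\[H_Y((k+1)D)\geq\deg(Y_e)\binom{D+e}{e}.\]

On the other hand, $H_Y(D)$ counts the standard monomials of degree at most $D$ for the ideal of $Y$ and a graded monomial order. These are closed under taking divisors. Dividing exponents by $k+1$ and rounding down shows that $H_Y((k+1)D)\leq(k+1)^kH_Y(D)$. So the components of $Y$ form the required cover.
\end{proof}

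\subsection{Construction of the cells}
Assume now that $F$ has residue field $\Fq$. We first partition a set that is well distributed on one irreducible variety.

\begin{prop}\label{prop: piece}
Let $W\subseteq K^k$ be irreducible of dimension $e\geq1$ and degree $\delta$, and let $D\geq 1$. Suppose that $A\subseteq W\cap F^k$ is finite and that $|Z|\leq uH_Z(D)$ for all $Z\subseteq A$. Then $A$ has a partition into at most $\delta((q+1)D)^e$ cells with the following property. If $f,g$ have degree at most $c$, where $c\geq1$, then $U_{f,g}$ crosses at most $c\delta((q+1)D)^{e-1}$ cells, and these contain at most $uc\delta(2D)^{e-1}$ points.
\end{prop}
\begin{proof}
Assume $A\neq\emptyset$. The rank of the image of $Z$ under the Veronese map of degree $D$ is $H_Z(D)$. By Lemma \ref{lem: balance}, there is a basis $X_1,\dots,X_N$ of the polynomials over $F$ of degree at most $D$ such that the reductions $\bar a\in\mathbb P^{N-1}(\Fq)$ of the vectors $(X_i(a))_i$ satisfy
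\begin{equation}\label{eq: balanced}
|Z|\leq u\,\rrk Z\qquad(Z\subseteq A).
\end{equation}
Since $\Bbbk$ is infinite, there is an $\OO$-linear combination $\Lambda$ of the $X_i$ with $v(\Lambda(a))=\min_iv(X_i(a))$ for all $a\in A$. Put $\xi_i:=X_i/\Lambda\in K(W)$ and $R:=\OO[\xi_1,\dots,\xi_N]$. The fraction field of $R$ is $K(W)$. Let $\tilde R$ be the integral closure of $R$ in this field.

Evaluation at $a\in A$ is an $\OO$-algebra homomorphism $R\to\OO$. As $K$ is algebraically closed and $\OO$ is integrally closed, it extends to a homomorphism $\phi_a:\tilde R\to\OO$. Fix one extension for each $a$, and put $\nn_a:=\phi_a^{-1}(\mm)$. The \emph{cells} are the fibres of $a\mapsto\nn_a$. All points of a cell have the same reduction $\bar a$, and we say that the cell \emph{lies over} $\bar a$.

Given $f,g$, assume by Remark \ref{rem: no zeros} that they have no zeros on $A$, and put $h:=f/g\in K(W)^\times$. Call the cell with ideal $\nn$ \emph{exceptional} if neither $h$ nor $h^{-1}$ lies in $\tilde R_\nn$.

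Every cell crossed by $U_{f,g}$ is exceptional. To see this, note that $f/\Lambda^c$ and $g/\Lambda^c$ lie in $K\cdot R$. So if $h\in\tilde R_\nn$, then $f(a)/g(a)=\phi_a(h)\in\OO$ for each $a$ in the cell, and the cell misses $U_{f,g}$. If $h\notin\tilde R_\nn$ but $h^{-1}\in\tilde R_\nn$, then $h^{-1}$ is not a unit. Hence $g(a)/f(a)\in\mm$ throughout the cell, and the cell lies in $U_{f,g}$.

\medskip
\underline{Claim:} Let $\Sigma\subseteq\mathbb P^{N-1}(\Bbbk)$ be a finite set defined by forms of degree $j$. At most $\delta(jD)^e$ cells lie over $\Sigma$, and at most $c\delta(jD)^{e-1}$ of them are exceptional.

\begin{proof}[Proof of Claim]
We prove the second bound first. We may assume that some cell is exceptional, so that $h\notin K$. Choose a finitely generated $R$-algebra $R'\subseteq\tilde R$ on which distinct ideals $\nn_a$ have distinct traces. Put $S:=R'[h]$ and $\bar S:=S/\mm S$. Any $e+1$ elements of $S$ satisfy a polynomial relation over $K$, which can be scaled to have a primitive coefficient vector. Hence $\dim\bar S\leq e$.

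Choose $\lambda\in\OO$ so that $t_1:=h-\lambda$ lies in no minimal prime of $\bar S$. Then $\bar S/(t_1)$ has dimension at most $e-1$. It is a quotient of $R'/\mm R'$, so the $\xi_i$ define a map with finite fibres from its spectrum to $\mathbb P^{N-1}_\Bbbk$. Consequently, a generic form of degree $j$ vanishing on $\Sigma$ does not vanish identically on a given positive-dimensional subvariety of this spectrum. By lifting such forms to $\OO$ and evaluating them at $\xi$, we successively obtain $t_2,\dots,t_e\in R$ with $\dim\bar S/(t_1,\dots,t_i)\leq e-i$.

We can also make $t_1,\dots,t_e$ algebraically independent over $K$. If $t_i$ is algebraic over $K(t_1,\dots,t_{i-1})$, choose $\xi_l$ transcendental over this field and add $\alpha\xi_l$ to $t_i$, with $0\neq\alpha\in\mm$. This does not change $t_i$ in $\bar S$. Now $t_1$ is a quotient of polynomials of degree at most $c$, and the other $t_i$ are quotients of polynomials of degree at most $jD$. By B\'ezout's theorem,
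\[[K(W):K(t_1,\dots,t_e)]\leq c\delta(jD)^{e-1}.\]

Let $T:=\OO[t_1,\dots,t_e]$. This is a polynomial ring over $\OO$, so it is integrally closed. The fibre of $\Spec S$ over $(\mm,t_1,\dots,t_e)$ is finite, and its points have residue field $\Bbbk$. By Fact \ref{fact: ZMT}, they give distinct maximal ideals of the integral closure $T'$ of $T$ in $S$. Choose $\theta\in T'$ with distinct residues at these ideals. Its minimal polynomial over $K(t_1,\dots,t_e)$ has coefficients in $T$, and all the residues are roots of the reduction of that polynomial. So the fibre has at most $c\delta(jD)^{e-1}$ points.

Finally, consider an exceptional cell over $\Sigma$, with ideal $\nn$. By Fact \ref{fact: u}, every polynomial over $R'$ vanishing at $h$ has all its coefficients in $\nn$. Hence $R'\to\tilde R/\nn=\Bbbk$ extends to a homomorphism $S\to\Bbbk$ sending $h$ to the residue of $\lambda$. It kills $\mm$ and all the $t_i$, so it is a point of the fibre. Distinct cells give distinct points, by the choice of $R'$.

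For the first bound, repeat the argument with $S:=R'$, obtaining all of $t_1,\dots,t_e$ from forms of degree $j$ vanishing on $\Sigma$.
\end{proof}

The set $\mathbb P^{N-1}(\Fq)$ is defined by the forms $Y_i^qY_l-Y_iY_l^q$. The claim with $j=q+1$ therefore gives both bounds on the number of cells.

Let $Z$ be the union of the exceptional cells, and let $\Sigma$ be a maximal linearly independent subset of $\{\bar a:a\in Z\}$. A linearly independent set of projective points is defined by quadrics, as one sees by taking them to be coordinate points. The claim with $j=2$ gives $\rrk Z=|\Sigma|\leq c\delta(2D)^{e-1}$. Now apply \eqref{eq: balanced}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: partition}]
If $m\leq r^k$, use singletons. Otherwise put $u:=m/r^k>1$. We split $A$ into pieces $A_i$, each with an irreducible variety $W_i\supseteq A_i$ and an integer $D_i\geq r$.

Let $A'$ be the set of points not yet assigned. Let $D_i$ be the least integer $D\geq r$ such that
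\begin{equation}\label{eq: nonconcentration}
|A'\cap W|\leq u\deg(W)D^{\dim W}\quad\text{for all irreducible }W\subseteq K^k.
\end{equation}
Such an integer exists, since the condition is automatic when $W$ is a point. If $D_i=\lceil r\rceil$, put $A_i:=A'$ and $W_i:=K^k$, and stop. Otherwise, choose $W_i$ violating \eqref{eq: nonconcentration} for $D=D_i-1$, put $A_i:=A'\cap W_i$, and continue. In the latter case $\dim W_i\geq1$ and $|A_i|\geq2^{-k}u\deg(W_i)D_i^{\dim W_i}$. It follows that
\[\sum_i\deg(W_i)D_i^{\dim W_i}\leq2^{k+1}r^k,\qquad\sum_i\deg(W_i)D_i^{\dim W_i-1}\leq2^{k+1}r^{k-1}.\]

By \eqref{eq: nonconcentration} and Lemma \ref{lem: cover}, each $Z\subseteq A_i$ has size $O_k(uH_Z(D_i))$. Apply Proposition \ref{prop: piece} to each piece and add the resulting bounds. A cell crossed by $U$ is crossed by one of the sets $U_{f,g}$ defining it, and $ur^{k-1}=m/r$, so the theorem follows.
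\end{proof}

\section{Incidence bounds for fields with finite residue field}\label{sec: finite residue}

\subsection{General bound}

\begin{theorem}\label{thm: general}
Let $(F,v)$ have residue field $\Fq$, let $k,\ell,d\geq2$, and let $E\subseteq F^k\times F^\ell$ be valuative of complexity at most $c$. Suppose that $|A|=m$, $|B|=n$ and $E(A,B)$ is $K_{d,s}$-free. Then, for either choice of $e\in\{d,\ell\}$ and with $\epsilon:=\frac{e-1}{ke-1}$,
\[|E(A,B)|=O_{k,\ell,c,d,s}\big(q^{(k-1)\epsilon}\,m^{1-\epsilon}n^{1-\frac{1-\epsilon}{e}}+m+n\big).\]
\end{theorem}

The choice $e=d$ gives Theorem \ref{thm: intro 1}. The choice $e=\ell$ gives the exponents known for semi-algebraic relations over $\mathbb R$ \cite{FPSSZ,TY}.

\begin{proof}
By Fact \ref{fact: KST} or Corollary \ref{cor: VC}, for all $A'\subseteq A$ and $B'\subseteq B$,
\begin{equation}\label{eq: weak}
|E(A',B')|=O\big(|A'||B'|^{1-1/e}+|B'|\big).
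\end{equation}
Assume $m,n\geq1$, and define $r>0$ by $r^{ke-1}=m^e/(nq^{e(k-1)})$. The first term of the asserted bound is then
\[T:=n(qr)^{k-1}=m(n/r)^{1-1/e}.\]
If $r<1$, then \eqref{eq: weak} suffices. Otherwise apply Theorem \ref{thm: partition} to $A$. We count the edges $(a,b)$ according to the cell $\Delta$ containing $a$ and the fibre $E_b\subseteq F^k$.

\underline{Case 1:} $E_b$ crosses $\Delta$. Let $n_\Delta$ be the number of $b\in B$ for which this happens. Then $\sum n_\Delta=O(T)$ and $\sum|\Delta|n_\Delta=O(mn/r)$. By \eqref{eq: weak} and H\"older's inequality, the number of these edges is at most a constant times
\[\sum_\Delta\big(|\Delta|n_\Delta^{1-1/e}+n_\Delta\big)\leq m^{1/e}\Big(\sum_\Delta|\Delta|n_\Delta\Big)^{1-1/e}+\sum_\Delta n_\Delta=O(T).\]

\underline{Case 2:} $\Delta\subseteq E_b$ and $|\Delta|\geq d$. Each such cell lies in fewer than $s$ fibres, so there are at most $sm$ such edges.

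\underline{Case 3:} $|\Delta|<d$. These cells contain $O((qr)^k)$ points in total. By the second bound of Corollary \ref{cor: VC}, they meet $O(n(qr)^{k-1}+m)=O(T+m)$ edges.
\end{proof}

\subsection{Point-line incidence bound and sharpness}
The following is a version of the grid of Elekes. For $k=2$, Bays and Martin \cite{BM} observed that such a grid gives the exponent $4/3$.

\begin{example}\label{ex: sharp}
Let $F=\Fq(t)$, and let $V_j$ be the set of polynomials in $\Fq[t]$ of degree less than $j$. Define $E\subseteq F^k\times F^2$ by $y_2=x_0+x_1y_1+\dots+x_{k-1}y_1^{k-1}$. This relation is $K_{2,k}$-free, hence $K_{d,k}$-free for each $d\geq2$. For $i,j\geq1$, put
\[A:=\prod_{h=0}^{k-1}V_{j+(k-1-h)(i-1)},\qquad B:=V_i\times V_{j+(k-1)(i-1)}.\]
Every element of $A$ has $q^i$ neighbours in $B$, so $|E(A,B)|=q^im$.
\begin{enumerate}
\item[(i)] Fix $q$ and $i$, and let $j\to\infty$. Then $m=\Theta(n^k)$. If $\epsilon>\frac{d-1}{kd-1}$, the expression inside \eqref{eq: shape} is $(1+o(1))m$. As $i$ is arbitrary, the bound \eqref{eq: shape} fails, even with a constant depending on $q$. Dummy coordinates give the same conclusion for all $\ell\geq2$.
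\item[(ii)] If $i=1$, then $m=q^{kj}$ and $n=q^{j+1}$. For $d=2$ the main term in Theorem \ref{thm: intro 1} equals $qm=|E(A,B)|$, while $m+n\leq2m$. So the power of $q$ is optimal for $d=2$ and every $k$.
\item[(iii)] If $k=2$, then $m=q^{i+2j-1}$, $n=q^{2i+j-1}$, and
\[|E(A,B)|=q^{2i+2j-1}=q^{1/3}(mn)^{2/3}.\]
\end{enumerate}
Part (i) concerns bounds of the form \eqref{eq: shape}. We do not claim that Theorem \ref{thm: intro 1} is tight for all $k,d$ and all relative sizes of $m$ and $n$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm: intro 2}]
Vertical lines contribute at most $m$ incidences. For the other lines, apply Theorem \ref{thm: general} to the relation $x_2=x_1y_1+y_2$, with $k=\ell=d=s=2$ and $\epsilon=1/3$. The last assertion is Example \ref{ex: sharp} (iii).
\end{proof}

\section{Incidence bounds for fields with finite algebraic part}\label{sec: algebraic part}

We now prove Theorem \ref{thm: intro 3}. We may assume $0<\eta\leq1/12$, and we put $\sigma:=2/3+\eta$.

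\subsection{Critical configurations}

\begin{definition}
Let $P$ and $L$ be nonempty finite sets of points and lines in $F^2$. The pair $(P,L)$ is \emph{$M$-critical} if
\begin{equation}\label{eq: critical}
I(X,Y)\leq M(|X||Y|)^\sigma+|X|+|Y|
\end{equation}
for all $X\subseteq P$ and $Y\subseteq L$, with equality for $(X,Y)=(P,L)$.
\end{definition}

In any configuration, a nonempty pair $(X,Y)$ maximizing $(I(X,Y)-|X|-|Y|)/(|X||Y|)^\sigma$ is $M$-critical, where $M$ is the maximum. So it suffices to prove that an $M$-critical pair satisfies $M\leq q^{1/3}$ once $M$ is sufficiently large in terms of $\eta$.

Fix such a pair, with $m$ points, $n$ lines and $I$ incidences. Put $J:=I-m-n=M(mn)^\sigma$ and $\kappa:=M^{-3}$. Since two points lie on at most one line, Cauchy-Schwarz gives $J\leq m\sqrt n$. Hence $J^3\geq M^3m^2n^2\geq M^3nJ^2$. Together with the dual estimate, this gives
\begin{equation}\label{eq: kappa}
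m,n\leq\kappa J\leq\kappa I.
\end{equation}
In particular $m,n\geq M^3$, because $I\leq mn$. Deleting a point and applying \eqref{eq: critical} shows that it lies on at least $J(1-(1-1/m)^\sigma)\geq\sigma J/m$ lines. Thus, for large $M$,
\begin{equation}\label{eq: degrees}
I(\{p\},L)\geq\frac I{2m}\geq5,\qquad I(P,\{l\})\geq\frac I{2n}\geq5\qquad(p\in P,\ l\in L).
\end{equation}

Write $\|X\|:=|X|/m$, $\|Y\|:=|Y|/n$ and $\mu(X,Y):=I(X,Y)/I$. By \eqref{eq: critical},
\begin{equation}\label{eq: normalized}
\mu(X,Y)\leq(\|X\|\|Y\|)^\sigma+\kappa(\|X\|+\|Y\|).
\end{equation}
If the sets $X_i$ are pairwise disjoint, and so are the sets $Y_i$, then $\sigma\geq2/3$ and H\"older's inequality give
\begin{equation}\label{eq: blocks}
\sum_i\mu(X_i,Y_i)\leq\Big(\sum_i\|X_i\|^2\Big)^{1/3}+2\kappa\leq\max_i\|X_i\|^{1/3}+2\kappa.
\end{equation}
Applying the first inequality to $(X,Y)$ and $(P\setminus X,L\setminus Y)$, we get
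\begin{equation}\label{eq: connected}
\mu(X,L\setminus Y)+\mu(P\setminus X,Y)\geq\tfrac23\|X\|(1-\|X\|)-2\kappa.
\end{equation}
The same inequalities hold with points and lines exchanged.

\subsection{Reduction at one valuation}

\begin{prop}\label{prop: local}
Let $0<\delta\leq1$, and let $M$ be sufficiently large in terms of $\eta$ and $\delta$. For every valuation $v$ on $F$ there is a projective change of coordinates over $F$ after which at most $\delta m$ points of $P$ have any given reduction, and at most $\delta n$ lines of $L$ have any given reduction.
\end{prop}
\begin{proof}
We write $o(1)$ for a quantity tending to $0$ as $M\to\infty$, with $\eta,\delta$ fixed and uniformly in everything else. Call $X\subseteq P$ \emph{$\alpha$-spread} if each line of the residue plane contains the reductions of at most $\alpha m$ points of $X$. Define $\alpha$-spread subsets of $L$ dually. We will find one large $o(1)$-spread set and then enlarge it.

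\medskip
\underline{Step 1:} Transversal lines.

A family of parallel lines has at most $m$ incidences, so by \eqref{eq: degrees} it has at most $2\kappa n\leq n/2$ members in $L$. Apply Lemma \ref{lem: balance} to the direction vectors of the lines, with $u=n/2$. After a linear change of coordinates, each reduced direction belongs to at most $n/2$ lines. We can therefore write $L=L_1\sqcup L_2$, where $\|L_1\|,\|L_2\|\geq1/4$ and the two parts share no reduced direction.

Put $\tau:=1/40$, and let $P_0$ be the set of points lying on at least $\tau I/m$ lines of each $L_i$. Apply the dual of \eqref{eq: connected} with $Y=L_1$ and with $X$ the set of points on fewer than $\tau I/m$ lines of $L_2$. This gives $2\tau+\mu(P_0,L)\geq1/8-2\kappa$. By \eqref{eq: normalized}, $\|P_0\|\geq c_0$ for an absolute constant $c_0>0$. The definition of $P_0$ has the following consequence.
\begin{enumerate}
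\item[$(*)$] Given $p\in P_0$ and a direction in the residue plane, at least $\tau I/m$ lines of $L$ through $p$ have a different reduced direction.
\end{enumerate}

\underline{Step 2:} Few points lie in balls of intermediate mass.

A \emph{ball} is a set $\{z\in F^2:v(z-z_0)\geq\gamma\}$ or $\{z\in F^2:v(z-z_0)>\gamma\}$. Two balls are nested or disjoint. For a ball $\beta$, let $L_i(\beta)$ be the set of lines of $L_i$ meeting it, and put
\[x_\beta:=\|P_0\cap\beta\|,\qquad y_\beta:=\min(\|L_1(\beta)\|,\|L_2(\beta)\|).\]
A line of $L_1(\beta)$ and a line of $L_2(\beta)$ intersect inside $\beta$, because their primitive direction vectors form a basis over the valuation ring. Hence $\sum y_\beta^2\leq1$ for any family of disjoint balls.

By \eqref{eq: normalized}, $\tau x_\beta\leq(x_\beta y_\beta)^\sigma+2\kappa$. Call $\beta$ \emph{light} if $x_\beta<4\kappa/\tau$. If $\beta$ is not light, then $\tau x_\beta/2\leq(x_\beta y_\beta)^\sigma$, and so
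\[y_\beta^2\geq(\tau/2)^{2/\sigma}x_\beta^{2(1-\sigma)/\sigma}\geq(\tau/2)^3x_\beta^{1-\eta}.\]
Fix $\rho\in(0,c_0]$, depending only on $\eta$, with $(2/\tau)^3\rho^\eta\leq c_0/2$. Call $\beta$ \emph{heavy} if $x_\beta\geq\rho$, and \emph{intermediate} if it is neither light nor heavy. The points of $P_0$ that lie in intermediate balls are covered by disjoint intermediate balls, and for these
\[\sum x_\beta\leq\rho^\eta\sum x_\beta^{1-\eta}\leq c_0/2.\]
So the set $P_1$ of points of $P_0$ lying in no intermediate ball has $\|P_1\|\geq c_0/2$.

\medskip
\underline{Step 3:} One spread set.

The minimal sets of the form $P_0\cap\beta$ with $\beta$ heavy are disjoint. Choosing a point in each gives a nonempty set $O$, of size at most $1/\rho$, which meets every heavy ball. For $p\in P_1\setminus O$, choose $z_p\in O$ maximizing $v(p-z_p)$. The ball $\{z:v(z-p)>v(p-z_p)\}$ misses $O$ and contains $p$, so it is light. By the pigeonhole principle, $z_p$ is constant on a set $P_2$ with $\|P_2\|\geq c_0\rho/3$. Translate this common point to the origin.

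Let $X_\gamma:=\{p\in P_2:v(p)=\gamma\}$, and let $Y_\gamma$ be the set of lines of $L$ on which the maximum of $v$ is $\gamma$. Suppose a line through $p\in X_\gamma$ has a primitive direction vector $z$ whose reduction differs from that of the vector $p$. Then $v(p+tz)=\min(\gamma,v(t))$ for all $t$, so the line belongs to $Y_\gamma$. By $(*)$ and \eqref{eq: blocks},
\[\tau\|P_2\|\leq\sum_\gamma\mu(X_\gamma,Y_\gamma)\leq\max_\gamma\|X_\gamma\|^{1/3}+2\kappa.\]
So some $X^0:=X_\gamma$ has $\|X^0\|\geq w$, where $w\in(0,1/10]$ depends only on $\eta$. Dilate so that $\gamma=0$. The translation and dilation preserve directions, and the coordinates are now fixed. The points of $X^0$ reduce into the affine residue plane, and their residue classes are light balls.

Let $\bar l$ be a line of the affine residue plane. For $z\in\bar l$, let $X_z$ consist of the points of $X^0$ reducing to $z$. Let $Y_z$ consist of the lines of $L$ whose reduction passes through $z$ and differs from $\bar l$. Again by $(*)$ and \eqref{eq: blocks},
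\[\tau\sum_{z\in\bar l}\|X_z\|\leq\sum_{z\in\bar l}\mu(X_z,Y_z)\leq(4\kappa/\tau)^{1/3}+2\kappa.\]
Thus $X^0$ is $o(1)$-spread.

\medskip
\underline{Step 4:} Propagation.

Let $X$ be $\alpha$-spread, let $z$ be a point of the projective residue plane, and let $L_z$ be the set of lines of $L$ whose reduction contains $z$. The points of $X$ reducing to $z$ contribute at most $\alpha^{1/3}+2\kappa$ to $\mu(X,L_z)$. Group the other points, and the lines of $L_z$, according to the residue line through $z$ that they determine. Then \eqref{eq: blocks} gives $\mu(X,L_z)\leq2\alpha^{1/3}+4\kappa$. Hence, for $\theta>0$, the set
\[N(X):=\{l\in L:I(X,\{l\})\geq\theta I/n\}\]
is $(2\alpha^{1/3}+4\kappa)/\theta$-spread. Also $\mu(X,L\setminus N(X))\leq\theta$. The dual construction gives $N(Y)\subseteq P$ for $Y\subseteq L$, with the dual properties.

Take $\theta:=w\delta/20$ and $Y^0:=\emptyset$, and define
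\[X^{j+1}:=X^j\cup N(Y^j),\qquad Y^{j+1}:=Y^j\cup N(X^j).\]
For some $j\leq2/\theta^2$, both $\|X^{j+1}\setminus X^j\|$ and $\|Y^{j+1}\setminus Y^j\|$ are at most $\theta^2$. Put $X:=X^j$ and $Y:=Y^j$. These sets are $o(1)$-spread, since the number of steps is bounded. By \eqref{eq: normalized}, each of the two increments carries a proportion at most $\theta+o(1)$ of the incidences. Therefore
\[\mu(X,L\setminus Y)+\mu(P\setminus X,Y)\leq4\theta+o(1).\]
As $\|X\|\geq w$, inequality \eqref{eq: connected} gives $1-\|X\|\leq6\theta/w+o(1)\leq\delta/3$. By \eqref{eq: degrees} we then have $\mu(X,L)\geq1/3$, so $\mu(X,Y)\geq1/4$, and \eqref{eq: normalized} gives $\|Y\|\geq1/10\geq w$. The dual of \eqref{eq: connected} now yields $1-\|Y\|\leq\delta/3$. Since $X$ and $Y$ are $o(1)$-spread, the proposition follows.
\end{proof}

\subsection{The product formula}
Replacing $F$ by a subfield, we may assume that it is finitely generated over $\Fq$. The prime divisors of a normal projective model of $F$ give the following.

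\begin{fact}[{See \cite[Section 1.4]{BG}}]\label{fact: product}
There is a family of $\mathbb Z$-valued valuations $v$ on $F$, with weights $d_v>0$, such that each $x\in F^\times$ has $v(x)=0$ for all but finitely many $v$ and satisfies $\sum_vd_v\,v(x)=0$. If $v(x)=0$ for all $v$, then $x$ is algebraic over $\Fq$.
\end{fact}

We apply this to paths of length three in the incidence graph. The connection between such paths and Fact \ref{fact: ST} goes back to de Caen and Sz\'ekely \cite{dCS}.

\begin{proof}[Proof of Theorem \ref{thm: intro 3}]
Let $\delta$ be small in terms of $\eta$, and let $M$ be large in terms of both. For each $v$ in Fact \ref{fact: product}, choose coordinates as in Proposition \ref{prop: local}. For all but finitely many $v$, reduction in the original coordinates is injective on $P$ and on $L$, and we keep those coordinates.

Represent points and lines by primitive vectors in the coordinates chosen for $v$. For $p\notin l$, $p\neq p'$ and $l\neq l'$, define non-negative integers
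\[\lambda_v(p,l):=v(l\cdot p),\qquad\lambda_v(p,p'):=v(p\times p'),\qquad\lambda_v(l,l'):=v(l\times l').\]
Put $\lambda(p,l):=\sum_vd_v\lambda_v(p,l)$. If we instead use fixed representatives, and $g_v$ is the matrix of the coordinate change, then $\lambda_v(p,l)=v(l\cdot p)-v(g_vp)-v(lg_v^{-1})$. So the product formula gives real-valued functions $h$ on $P$ and on $L$ with
\begin{equation}\label{eq: heights}
\lambda(p,l)=h(p)+h(l)\qquad(p\notin l).
\end{equation}

A \emph{path} is a tuple $(p,l',p',l)$ from $P$ and $L$ with $p,p'\in l'$, $p'\in l$, $p\neq p'$ and $l\neq l'$. Its ends satisfy $p\notin l$, and
\begin{equation}\label{eq: factorization}
\lambda_v(p,l)=\lambda_v(p,p')+\lambda_v(l,l').
\end{equation}
Indeed, in a suitable basis over the valuation ring, $p'=(1,0,0)$ and $l'=(0,0,1)$. Then $p=(*,x,0)$ and $l=(0,y,*)$, and \eqref{eq: factorization} says that $v(xy)=v(x)+v(y)$.

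Choose a random path as follows. Pick an incidence $(p',l')$ uniformly. Then independently pick $p$ uniformly among the other points of $P$ on $l'$, and $l$ uniformly among the other lines of $L$ through $p'$. The triple $(p,l',p')$ has a distribution symmetric in $p$ and $p'$, and dually. So by \eqref{eq: degrees}, $p$ takes each value with probability at least $1/(2m)$, and $l$ with probability at least $1/(2n)$. Put $H:=\mathbb E\,\lambda(p,l)\geq0$. We will show that $H=0$.

\medskip
\underline{Claim 1:} $\displaystyle\frac1{mn}\sum_{p_0\notin l_0}\lambda(p_0,l_0)\leq16H$, where the sum is over non-incident pairs in $P\times L$.

\begin{proof}[Proof of Claim]
Take two independent random paths, with ends $(p,l)$ and $(p^*,l^*)$. If $p\notin l^*$ and $p^*\notin l$, then \eqref{eq: heights} and non-negativity give
\[\lambda(p,l^*)\leq\lambda(p,l^*)+\lambda(p^*,l)=\lambda(p,l)+\lambda(p^*,l^*).\]
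Condition on $p$, $l'$ and the second path. The event $p^*\in l$ requires either that $p'=p^*$, or that $p'\neq p^*$ and $l$ is the line joining them. By \eqref{eq: degrees}, each has probability at most $1/4$. Taking expectations, we get $\frac12\cdot\frac1{4mn}\sum_{p_0\notin l_0}\lambda(p_0,l_0)\leq2H$.
\end{proof}

\underline{Claim 2:} There is an absolute constant $C$ such that, for every $v$ and every integer $i\geq1$,
\[\mathbb P\big[\lambda_v(p,p')\geq i\big]\leq\frac{C(\kappa+\delta^{3\eta})}{mn}\,\big|\{(p_0,l_0):p_0\notin l_0,\ \lambda_v(p_0,l_0)\geq i\}\big|.\]
The same bound holds for $\mathbb P[\lambda_v(l,l')\geq i]$.

\begin{proof}[Proof of Claim]
By duality it suffices to treat points. Two distinct points have $\lambda_v\geq i$ exactly when they agree projectively modulo the $i$-th power of the maximal ideal. Let $X\subseteq P$ be a class of this equivalence relation, of size $a\geq2$. By our choice of coordinates, $a\leq\delta m$. Let $Y$ be the set of lines of $L$ meeting $X$, and put $b:=|Y|$.

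Every non-incident pair in $X\times Y$ has $\lambda_v\geq i$. At most one line contains more than $(a+1)/2$ points of $X$, so there are at least $(b-1)(a-1)/2\geq ab/8$ such pairs. The sets $X\times Y$ for different classes are disjoint. It therefore suffices to show that
\begin{equation}\label{eq: class}
\mathbb P[p,p'\in X]=O\Big((\kappa+\delta^{3\eta})\frac{ab}{mn}\Big).
\end{equation}

Let $Q$ be the number of ordered pairs of distinct points of $X$ joined by a line of $L$, and put $r:=I/(2m)$. We first show that
\begin{equation}\label{eq: pairs}
rQ\leq8ab+18M^3(ab)^{1+3\eta}.
\end{equation}
If $ra\leq3b$, this follows from $Q\leq a^2$. Otherwise, $ra\leq I(X,Y)\leq M(ab)^\sigma+a+b$ and $r\geq5$ give $ra\leq3M(ab)^\sigma$. List the numbers $|X\cap l|-1$, for $l\in Y$, as $x_1\geq\dots\geq x_b\geq0$. By \eqref{eq: critical}, $x_1+\dots+x_j\leq a+Ma^\sigma j^\sigma$ for each $j$. Summation by parts and the inequality $j^\sigma-(j-1)^\sigma\leq j^{\sigma-1}$ give
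\[\sum_jx_j^2\leq ax_1+Ma^\sigma\sum_jx_jj^{\sigma-1}\leq ax_1+\frac12\sum_jx_j^2+\frac12M^2a^{2\sigma}\sum_{j\leq b}j^{2\sigma-2}.\]
The last sum is at most $3b^{2\sigma-1}$. Hence
\[Q=\sum_jx_j(x_j+1)\leq2\sum_jx_j^2\leq4ax_1+6M^2a^{2\sigma}b^{2\sigma-1}.\]
Some line contains $x_1+1$ points of $X$. Each of them lies on at least $r-1$ further lines of $Y$, and these lines are all distinct. So $rx_1\leq2b$. Together with $ra\leq3M(ab)^\sigma$, this proves \eqref{eq: pairs}.

By \eqref{eq: degrees}, each of the $Q$ pairs occurs as $(p,p')$ with probability at most $4n/I^2=8rmn/I^3$. Now \eqref{eq: class} follows from \eqref{eq: pairs}, since $I^3\geq M^3(mn)^{2+3\eta}$ and $ab\leq\delta mn$.
\end{proof}

Sum both bounds of Claim 2 over $i$, and then over $v$ with weights $d_v$. By \eqref{eq: factorization} and Claim 1,
\[H\leq32C(\kappa+\delta^{3\eta})H.\]
For $\delta$ small and $M$ large, this forces $H=0$. Every path has positive probability, so $\lambda_v(p,p')=0$ for all $v$ and all distinct $p,p'\in P$ on a common line of $L$.

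Thus any four distinct points of $P$ on a line of $L$ have distinct reductions at every $v$. Their cross-ratio, which does not depend on the coordinates, is a unit at every $v$. By Fact \ref{fact: product} it lies in the algebraic part $\Fq$ of $F$. A point of a line is determined by its cross-ratio with three fixed points, so each line of $L$ contains at most $q+1$ points of $P$. By \eqref{eq: kappa}, we conclude that $M^3n\leq J\leq I-n\leq qn$, as required.
\end{proof}

\end{document}
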